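\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\WF}{\mathcal{WF}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}
\title{Higher dilations for the Milnor fiber of a rational singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Liouville domain admits a higher dilation if the unit vanishes in its completed periodic symplectic cohomology.
We prove that the Milnor fiber of an isolated hypersurface or complete intersection singularity of dimension at least two admits one if and only if the singularity is rational. No homogeneity is assumed.
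The main tool is the categorical variation operator, the cone of a natural map from a Lagrangian to its monodromy image.
For a rational singularity, its iterates recover the wrapped Fukaya category degree by degree, and this allows us to compute periodic cyclic homology.
In particular, these Milnor fibers contain no exact Lagrangian tori.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our aim is to decide which Milnor fibers admit a higher dilation. We do so by iterating the variation operator on the wrapped Fukaya category.

Let $(X,0)$ be an isolated complete intersection singularity of dimension $d\geq 2$, for instance a hypersurface $\{f=0\}\subset\C^{d+1}$. Its Milnor fiber $M$ is a Weinstein domain, and we write $\mu$ for the rank of $H_d(M)$. The singularity is \emph{rational} if the structure sheaf of a resolution has no higher direct images. Since $X$ is Gorenstein, this is the same as being canonical. The rational examples include the simple surface singularities and all isolated compound Du Val singularities.

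The symplectic cochain complex $SC^*(M)$ carries a circle action, and hence a completed periodic cohomology $\widehat{PSH}{}^*(M)$ over $\Q((u))$. One says that $M$ admits a \emph{higher dilation} if the unit is zero there. This property produces holomorphic curves through every point of $M$, and it restricts the exact Lagrangians that $M$ can contain.

We begin with some history. Seidel and Solomon \cite{SS} introduced dilations, which are classes in $SH^1$ sent to the unit by the BV operator. Seidel \cite{SeDis} used them to study Lagrangian spheres. They exist for hypersurface singularities whose Hessian has rank at least three, but not for general ones. Zhao \cite{Zhao} defined higher dilations, and Zhou \cite{Zhou} refined them into a hierarchy of $k$-dilations. Zhou found these on the Fermat fibers $z_0^m+\dots+z_d^m=1$ with $m\le d$. Li \cite{Li} related the parallel notion of a cyclic dilation to exact Calabi--Yau structures, treated the Fermat cubic threefold, and proposed that existence is governed by log Kodaira dimension. Further examples come from these by passing to subdomains or to total spaces of Lefschetz fibrations. To our knowledge, no criterion was available for a general singularity. We prove the following.

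\begin{thm}[See Theorems \ref{thm:HP} and \ref{thm:converse}]\label{thm:main}
Let $M$ be the Milnor fiber of an isolated complete intersection singularity $(X,0)$ of dimension $d\geq2$. With rational coefficients, the following are equivalent.
\begin{enumerate}
\item $(X,0)$ is rational.
\item $M$ admits a higher dilation.
\item $M$ admits a $k$-dilation for some $k$.
\item $M$ is $(1,\Lambda)$-uniruled for some $\Lambda$.
\end{enumerate}
\end{thm}

The starting point is an idea of Bae, Cho, Choa and Jeong \cite{BCCJ}. Let $\rho$ be the monodromy. They lift the classical variation $l\mapsto\rho_*l-l$ to the wrapped Fukaya category $\WF(M)$ by taking the cone
\[
\mathcal V(K)=\operatorname{Cone}\big(K\to\rho(K)\big)
\]
of a natural morphism. Although $K$ may have infinite-dimensional Floer cohomology, $\mathcal V(K)$ is proper. We regard $\rho^{-1}\to\mathrm{Id}$ as the inclusion of an ideal, whose powers are the $\rho^{-k}$. The variation is then the first layer of an adic filtration of $\WF(M)$, and every layer is proper. The question is whether this filtration converges. In Section \ref{sec:phase} we show that it does for rational singularities.

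\begin{thm}[See Theorem \ref{thm:degree}]
If $X$ is rational and $K,K'$ are graded conical Lagrangian discs, then there are $c,C>0$ such that
\[
HW^i\big(K,\rho^{-k}(K')\big)=0\qquad\text{for all } k\geq 0 \text{ and } i>C-ck .
\]
\end{thm}

Periodic cyclic homology is insensitive to nilpotent thickenings. In Section \ref{sec:algebra} we prove the form of this principle that applies to our filtration. It compares $\WF(M)$ with a Fukaya--Seidel category, whose cyclic homology is elementary. In Section \ref{sec:rational} we deduce the following, which contains the implication (1)$\Rightarrow$(2).

\begin{thm}[See Theorem \ref{thm:HP}]
If $X$ is rational, then $\widehat{PSH}{}^*(M)$ has rank $\mu$ over $\Q((u))$. It is concentrated in degrees congruent to $d$ modulo $2$, and the unit vanishes in it.
\end{thm}

In Section \ref{sec:nonrational} we prove (4)$\Rightarrow$(1) by degenerating holomorphic discs onto a divisor that computes a log canonical threshold. We then draw some consequences.

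\begin{cor}\label{cor:main}
Let $X$ be rational.
\begin{enumerate}
\item $M$ contains no closed exact Lagrangian that is aspherical and spin. In particular it contains no exact Lagrangian torus.
\item The smooth Calabi--Yau structure of $\WF(M)$ is exact.
\item If the Milnor fiber of another isolated complete intersection singularity $X'$ of dimension $d$ embeds exactly in the completion of $M$, then $X'$ is rational.
\end{enumerate}
\end{cor}

For $d=2$, statement (1) is contained in work of Ritter \cite{Rit}, and Keating \cite{Kea} constructed exact tori for all non-simple hypersurface singularities. We do not construct tori in higher dimensions, and we do not compute the least $k$ in Theorem \ref{thm:main}(3). Statement (3) is a symplectic counterpart of Elkik's theorem \cite{Elk} that deformations of rational singularities are rational.

\subsection{Relation to earlier works}
In \cite{BCCJ}, the morphism $K\to\rho(K)$ comes from a class $\Gamma$ in the symplectic cohomology of $\rho^{-1}$. The authors compare it with the morphism given by the cup and cap functors, and conjecture that the two agree. We use the second description, because it makes the quotient by our ideal an algebra. We do not use or prove their conjecture.

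For weighted homogeneous singularities, a power of $\rho$ acts as a shift. Seidel \cite{SeGr,SeBook} used this to prove generation by vanishing cycles, and Lekili and Ueda \cite{LU} used it to prove Koszul duality. Our degree estimate replaces the shift by an inequality. That discrepancies control Conley--Zehnder indices of closed orbits is due to McLean \cite{McDisc,McMult}; see also the monodromy at radius zero of \cite{BP}, on which \cite{BCCJ} relies. We need a bound at every point and for all iterates, and we obtain it from a metric of Poincar\'e type \cite{CG}.

Section \ref{sec:algebra} adapts arguments of Goodwillie \cite{Goo} and Cuntz and Quillen \cite{CQ} to algebras that need not be connective. Van den Bergh \cite{VdB} used Goodwillie's theorem in a similar way, to show that complete connective Calabi--Yau algebras are exact. The passage from holomorphic discs to affine lines in Section \ref{sec:nonrational} follows the strategy of \cite{McUni}.

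\section{Higher dilations and the variation triangle}\label{sec:setup}

Coefficients are in $\Q$ and complexes are graded cohomologically. Thus $HP_j$ and $HC^-_j$ lie in degree $-j$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Milnor fiber and monodromy $\rho$}\label{subsec:milnor}
We refer to \cite{Loo} for the facts used here. Write $X=\{f_1=\dots=f_N=0\}\subset\C^{d+N}$, with $N$ minimal and the $f_i$ polynomials. For a general choice of the equations, every $X_j=\{f_1=\dots=f_j=0\}$ has an isolated singularity. Until Section \ref{sec:nonrational} we put $\cX=X_{N-1}$ and $f=f_N$. Let $\Omega$ be a generator of the dualizing sheaf of $\cX$.

For a strictly plurisubharmonic function $\varphi$ we use the Liouville form $\lambda_\varphi=\im\partial\varphi$, so that $d\lambda_\varphi=i\partial\bar\partial\varphi$. The Milnor fiber $M$ is the part of $\cX\cap\{f=\epsilon\}$ in a small ball, with $\varphi=|z|^2$. It is $(d-1)$-connected, and it is graded by $\Omega/df$.

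By an \emph{automorphism} of the completion $\widehat M$ we mean a diffeomorphism $\Phi$ with $\Phi^*\lambda=a\lambda+dF$, where $a>0$ is constant and $F$ has compact support. Graded automorphisms act on graded exact conical Lagrangians, and isotopic ones give isomorphic objects of $\WF(M)$.

A bundle of Liouville domains over the circle, with a fiberwise complex volume form, has a monodromy \cite[Proposition 11.8]{CE}. This is a graded automorphism whose isotopy class is unchanged by homotopies of the bundle. For the fibers of $f$ over the counterclockwise circle $|f|=\epsilon$, we obtain $\rho$. Near the boundary, both the bundle and $\Omega/df$ extend over the disc. So $\rho$ has a compactly supported representative, whose grading is trivial at infinity.

We will use the following standard freedom in the choice of potential.

\begin{lemma}\label{lem:rug}
Suppose $X$ is the central fiber of a flat map from a germ $\mathcal Y$. Let the functions $g_k$ on $\mathcal Y$ have the origin as their only common zero, and put
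\begin{equation}\label{eq:phi0}
\varphi_0=|z|^2+\log\textstyle\sum_k|g_k|^2 .
\end{equation}
For $c_0\ll0$, the restriction of $\varphi_0$ to $X\setminus0$ has no critical point with $\varphi_0\le c_0+1$. The domains $\{\varphi_0\le c_0\}$ in the nearby smooth fibers, with the form $\lambda_{\varphi_0}$, are homotopic as a family to the standard Milnor fibers.
\end{lemma}
\begin{proof}
Along a real analytic arc leaving the origin, both $|z|^2$ and $e^{\varphi_0}$ are initially increasing. By the curve selection lemma, there is a punctured neighborhood of $0$ in $X$ on which no convex combination of the two has a critical point. These combinations are strictly plurisubharmonic, and their sublevel sets give a homotopy. Finally, interpolate between $e^{\varphi_0}$ and $\varphi_0$, which have the same level sets.
\end{proof}

\subsection{Periodic symplectic cohomology}
The circle action on $SC^*(M)$ is encoded by a differential $\delta_0+u\delta_1+\cdots$ on $SC^*(M)[[u]]$, where $|u|=2$. The unit has a canonical lift $\tilde 1$ to this complex.

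\begin{defn}[\cite{Zhao,Zhou}]
The domain $M$ admits a \emph{higher dilation} if $\tilde1$ vanishes in $\widehat{PSH}{}^*(M)=H^*\big(SC^*(M)((u))\big)$. It admits a \emph{$k$-dilation} if the image of $\tilde 1$ is exact in $u^{-k}SC^*(M)[[u]]/uSC^*(M)[[u]]$.
\end{defn}

A higher dilation is a $k$-dilation for some $k$, since a Laurent series has a pole of finite order.

\begin{defn}[\cite{McUni}]
A Liouville domain is \emph{$(1,\Lambda)$-uniruled} if the following holds. Let $J$ be a compatible almost complex structure that is convex near the boundary, and let $p$ be an interior point near which $J$ is integrable. Then there is a proper $J$-holomorphic map from a simply connected Riemann surface to the interior, which passes through $p$ and has area at most $\Lambda$.
\end{defn}

A domain with a $k$-dilation is $(1,\Lambda)$-uniruled for some $\Lambda$ \cite{Zhou}. Uniruledness passes, with the same $\Lambda$, to exactly embedded Liouville domains of the same dimension, and the existence of $\Lambda$ is invariant under Liouville homotopy \cite{McUni}. In particular, the implications (2)$\Rightarrow$(3)$\Rightarrow$(4) of Theorem \ref{thm:main} are known.

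\begin{thm}[\cite{CDGG,GPS,GaTh,GaCyc}]\label{thm:OC}
For a graded Weinstein domain $M$ of dimension $2d$, the category $\WF(M)$ is generated by the cocore discs and is homologically smooth. The cyclic open--closed maps give compatible isomorphisms
\[
HC^-_j(\WF(M))\cong H^{d-j}\big(SC^*(M)[[u]]\big),\qquad HP_j(\WF(M))\cong\widehat{PSH}{}^{d-j}(M).
\]
The class $\sigma\in HC^-_d(\WF(M))$ corresponding to $\tilde1$ is a smooth Calabi--Yau structure.
\end{thm}

\subsection{The variation triangle}
Let $E$ be the Milnor fiber of $\cX$, which is a ball if $\cX$ is smooth, and let $\mu'$ be its Milnor number. A generic perturbation of $f$ is a Lefschetz fibration $E\to\C$ with fiber $M$, with $\mu+\mu'$ critical points, and with total monodromy $\rho$. Let $\cA$ be the wrapped Fukaya category of $E$ stopped at a fiber, and let $\cup:\WF(M)\to\cA$ be the cup, or Orlov, functor.

\begin{thm}\label{thm:triangle}
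The following hold.
\begin{enumerate}
\item The $\mu+\mu'$ thimbles form a full exceptional collection in $\cA$. In particular $\cA$ is proper.
\item The quotient of $\cA$ by the image of $\cup$ is $\WF(E)$.
\item For every $K$, the map induced by $\cup$ fits into an exact triangle of $\WF(M)$-modules
\[
\hom\big(-,\rho^{-1}(K)\big)\longrightarrow\hom(-,K)\longrightarrow\hom_\cA(\cup-,\cup K).
\]
\end{enumerate}
\end{thm}

Parts (1) and (2) are generation by thimbles and stop removal \cite{GPS}. Part (3) is the description of the twist of the spherical functor $\cup$ as the monodromy \cite{Syl}; see also \cite{Jef} and \cite[Section 1.1]{BCCJ}. We write $\mathcal V(K)$ for the cone of the resulting map $K\to\rho(K)$. The third term of the triangle is then represented by $\mathcal V(\rho^{-1}K)$.

For example, let $X$ be an ordinary double point and $K$ a cotangent fiber of $M=D^*S^d$. Then $\rho^{-1}(K)\cong K[d-1]$. Evaluated on $K$, the triangle is $(x)\to\Q[x]\to\Q$ with $|x|=1-d$.

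\section{Phase of the monodromy of a rational singularity}\label{sec:phase}

Throughout this section $X$ is rational.

\subsection{Gain of a graded automorphism}
Equip $\widehat M$ with a compatible almost complex structure and a complex volume form $\Theta$. Outside a compact set we take them to be invariant under the Liouville flow, $\Theta$ up to a positive factor. The phase of a Lagrangian plane $\Pi$ is $\frac1\pi\arg\Theta(\Pi)\in\R/\Z$, and a grading is a real lift $\theta$. A transverse intersection point $x\in CF^*(K_0,K_1)$ satisfies
\begin{equation}\label{eq:deg}
\big|\deg x-\theta_{K_1}(x)+\theta_{K_0}(x)\big|\le d ;
\end{equation}
see \cite{SeGr}. The \emph{gain} of a graded automorphism $\Phi$ at $\Pi$ is $\theta(d\Phi(\Pi))-\theta(\Pi)$. Gains add under composition. The gain of a fixed $\Phi$ is bounded, because $\Phi$ commutes with the Liouville flow at infinity. Since $\Phi$ preserves degrees, \eqref{eq:deg} shows that its gains at two planes through the same point differ by at most $2d$.

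On a K\"ahler manifold we identify a real vector with its $(1,0)$-part. For a real function $h$, we define $h^\sharp$ by $\alpha(h^\sharp)=\langle\alpha,\partial h\rangle$ for all $(1,0)$-forms $\alpha$. If the K\"ahler form is $i\partial\bar\partial\varphi$, then $\varphi^\sharp$ is twice the Liouville field of $\lambda_\varphi$.

\begin{lemma}\label{lem:rate}
Let $\Theta$ be a holomorphic volume form on a K\"ahler manifold, $v$ a vector field with flow $\phi^t$, and $e_1,\dots,e_n$ a unitary frame at a point. Then
\[
\frac{d}{dt}\Big|_{t=0}\arg\Theta(d\phi^te_1,\dots,d\phi^te_n)=\im\big((\partial\log|\Theta|^2)(v)\big)+O(|\nabla v|).
\]
\end{lemma}
\begin{proof}
We have $\nabla\Theta=\partial\log|\Theta|^2\otimes\Theta$, and the covariant derivative of $d\phi^te_j$ at $t=0$ is $\nabla_{e_j}v$. Apply the Leibniz rule.
\end{proof}

\subsection{A metric of Poincar\'e type}
Choose a log resolution $Y\to\cX$ of $X$ that is the blow-up of an ideal $(g_k)$ supported at the origin. Let $D_0$ be the strict transform of $X$, and let $D_i$, $i\geq1$, be the exceptional divisors. Define integers by
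\[
m_i=\operatorname{ord}_{D_i}f,\qquad w_i=\operatorname{ord}_{D_i}(g_k),\qquad a_i=\operatorname{ord}_{D_i}(\Omega/f)+1 .
\]
Then $(m_0,w_0,a_0)=(1,0,0)$, and $m_i,w_i>0$ for $i\geq1$. As $X$ is canonical, inversion of adjunction \cite[Theorem 5.50]{KM} shows that $(\cX,X)$ is plt. This means that
\begin{equation}\label{eq:positive}
a_i>0\qquad\text{for all } i\geq1 .
\end{equation}
It also follows that $\cX$ is rational.

Let $\varphi_0$ and $c_0$ be as in Lemma \ref{lem:rug}. The form $i\partial\bar\partial\varphi_0$ extends to a K\"ahler form $\omega_Y$ on $Y$. All estimates below take place in the compact set $\{\varphi_0\le c_0\}\subset Y$. Choose sections $s_i$ cutting out $D_i$, and Hermitian norms such that $\ell_i=-\log\|s_i\|^2\geq1$. For a small fixed $\kappa>0$, put
\[
\varphi_s=\varphi_0-s\kappa\textstyle\sum_i\log\ell_i\quad(0\le s\le1),\qquad\varphi=\varphi_1 .
\]
These functions are strictly plurisubharmonic off $\bigcup D_i$, because
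\begin{equation}\label{eq:metric}
i\partial\bar\partial\varphi_s=\omega_Y-s\kappa\sum_i\frac{i\partial\bar\partial\ell_i}{\ell_i}+s\kappa\sum_i\frac{i\partial\ell_i\wedge\bar\partial\ell_i}{\ell_i^2}.
\end{equation}
From now on, norms and covariant derivatives refer to $i\partial\bar\partial\varphi$. We say that a real function $h$ has \emph{weight} $b=(b_i)$ if $h+\sum b_i\ell_i$ has bounded gradient and bounded Hessian. Set
\[
\ell=\max_i\ell_i,\qquad q(b,b')=\kappa^{-1}\textstyle\sum_ib_ib'_i\ell_i^2 .
\]

\begin{lemma}\label{lem:weights}
The functions $\varphi$, $\log|f|^2$ and $\log|\Omega/f|^2$ have weights $w$, $m$ and $a$. If $h,h'$ have weights $b,b'$, then
\[
|\nabla h|+|\nabla^2h|=O(\ell),\qquad\langle\partial h,\partial h'\rangle=q(b,b')+O(\ell).
\]
\end{lemma}
\begin{proof}
Work near a point lying on exactly the divisors $D_i$ with $i\in J$. Choose coordinates $y$ with $D_i=\{y_i=0\}$ for $i\in J$. The forms $\partial\ell_i$ for $i\in J$, together with the remaining $dy_j$, are a smooth frame of the logarithmic cotangent bundle. Use the coframe $e_i=\partial\ell_i/\ell_i$, $e_j=dy_j$. The dual vector $e_j^*$ is a smooth logarithmic field, and
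\[
e_i^*=-\ell_iy_i\big(\partial/\partial y_i+\text{a smooth logarithmic field}\big)\qquad(i\in J).
\]

Let $\mathcal B$ be the algebra generated by the smooth functions and by $1/\ell_i$, $y_i\ell_i^k$, $\bar y_i\ell_i^k$ for $i\in J$ and $k\geq0$. Its elements are bounded, and it is preserved by the frame vectors and their conjugates. The structure functions of the frame lie in $\mathcal B$. By \eqref{eq:metric}, the matrix of the metric has entries in $\mathcal B$ and is uniformly positive. So the Christoffel symbols are bounded. It follows that smooth functions, the functions $\log\ell_i$, and the logarithm of the determinant of this matrix have weight zero. It also follows that $|\nabla\ell_i|+|\nabla^2\ell_i|=O(\ell_i)$.

The weights of $\varphi$ and $\log|f|^2$ are now clear. The form $\Omega/f$ is the top wedge of the coframe multiplied by $\prod_{i\in J}y_i^{a_i}\ell_i$ and by a smooth nonvanishing function. This gives the third weight.

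For $i\in J$, the $i$-th row of the metric is $\kappa\delta_{ij}+O(|y_i|\ell_i)$. Hence the $i$-th row of its inverse is $\kappa^{-1}\delta_{ij}+O(|y_i|\ell_i)$. Since $|y_i|\ell_i^2$ is bounded, we get $\langle\partial\ell_i,\partial\ell_j\rangle=\kappa^{-1}\delta_{ij}\ell_i^2+O(\ell)$. The same formula holds trivially when $i$ or $j$ is not in $J$. The last assertion follows.
\end{proof}

\subsection{Reeb flow of the link}

\begin{prop}\label{prop:reeb}
There are a contact form on $\partial M$, with radial coordinate $r$ on the cylindrical end of $\widehat M$, and constants $c,C_0$ with the following property. Let $H=H(r)$ vanish for $r\le\frac12$, and suppose that $0\le H'\le1$ and that $H'=1$ for $r\geq1$. Then for all $t\geq0$, the gain of $\phi_H^t$ at any plane is at least $c\,tH'(r)-C_0$.
\end{prop}
\begin{proof}
Apply the construction of the previous subsection to the manifold $D_0$ and the divisors $D_i\cap D_0$, $i\geq1$. We keep the same notation. The residue $\Theta$ of $\Omega/f$ has order $a_i-1$ along $D_i\cap D_0$, so $\log|\Theta|^2$ has weight $a$.

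Let $\Sigma=\{\varphi=-L\}\subset X$ with $L$ large. Near the exceptional divisor, each $\partial\varphi_s$ is nowhere zero as a logarithmic form. By Gray stability and Lemma \ref{lem:rug}, $\Sigma$ is therefore contactomorphic to $\partial M$. Its Reeb field is $v=i\varphi^\sharp/|\partial\varphi|^2$.

On $\Sigma$ the quantity $\ell$ is comparable to $L$. By Lemma \ref{lem:weights}, $|\partial\varphi|^2$ is comparable to $L^2$ and $|\nabla v|=O(1/L)$. Consider a Lagrangian plane tangent to $\Sigma$. The Reeb flow keeps it Lagrangian, and by Lemma \ref{lem:rate} it changes $\arg\Theta$ at the rate
\[
q(a,w)/q(w,w)+O(1/L).
\]
By \eqref{eq:positive}, this is bounded below by a positive constant once $L$ is large. Fix such an $L$.

The link is simply connected for $d\geq3$, and it has finite fundamental group for $d=2$. So $H^1(\Sigma;\Z)=0$. On $\{r\geq\frac12\}$, the phase function of $\widehat M$ therefore differs by a bounded real function from the Liouville invariant extension of the one along $\Sigma$. On each level set of $r$, the map $\phi^t_H$ is the Reeb flow for time $tH'(r)$. This proves the claim for planes tangent to level sets. The gain at any other plane differs by at most $2d$.
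\end{proof}

Multiplying the contact form by a constant only rescales time. So we may assume that $\{r\le1\}$ lies in any prescribed neighborhood of the skeleton.

\subsection{A representative of the monodromy}

\begin{prop}\label{prop:monodromy}
There are a Liouville domain $M'$ homotopic to $M$, and a graded automorphism $g$ of its completion isotopic to $\rho$, such that $g(M')\subset M'$ and the gain of $g$ on $M'$ is bounded below by a positive constant.
\end{prop}
\begin{proof}
Put $h=\log|f|^2$ and $L=-\log\epsilon^2$, and work on the hypersurface $\{|f|=\epsilon\}$. There $\sum m_i\ell_i=L+O(1)$. Hence $\ell$ and $|\partial h|$ are comparable to $L$, and $\varphi_s=-\sum w_i\ell_i+O(\log L)$. Let $\alpha=\frac12\min_{i\geq1}w_i/m_i$. For small $\epsilon$,
\begin{equation}\label{eq:regions}
\varphi_s\geq-\alpha L\ \Rightarrow\ \ell_0\geq L/3,\qquad\qquad
\varphi\le-\alpha L\ \Rightarrow\ \max_{i\geq1}\ell_i\geq cL .
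\end{equation}
Let $\mathcal M'=\{|f|=\epsilon,\ \varphi\le-\alpha L\}$, and let $M'$ be its fiber over $f=\epsilon$.

\emph{Step 1: $\mathcal M'$ is homotopic to the Milnor fibration.}
The logarithmic forms $df/f$ and $\partial\varphi_0$ are linearly independent at every point of $D_0$. Indeed, their residues along $D_0$ are $1$ and $0$. Moreover $\partial\varphi_0$ does not vanish, by Lemma \ref{lem:rug} on $X\setminus0$ and because $w_i\ne0$ on $D_i$. The forms $\partial\log\ell_i$ are bounded in a logarithmic frame. So, $\kappa$ being small, $df/f$ and $\partial\varphi_s$ are independent on a fixed neighborhood of $D_0$, for all $s$.

By \eqref{eq:regions}, $\varphi_s$ thus has no fiberwise critical point with value at least $-\alpha L$. Start from the domains of Lemma \ref{lem:rug} and lower the level from $c_0$ to $-\alpha L$. Then let $s$ run from $0$ to $1$. This is the required homotopy.

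\emph{Step 2: a vector field.}
Define
\[
\xi=\frac{i\,h^\sharp}{|\partial h|^2},\qquad
Z=\varphi^\sharp-\frac{\langle\partial h,\partial\varphi\rangle}{|\partial h|^2}\,h^\sharp,\qquad
v=\xi-L^{-2}Z .
\]
The field $\xi$ generates counterclockwise symplectic parallel transport, and $Z$ is twice the Liouville field of the fibers. By Lemma \ref{lem:weights}, $|\nabla\xi|=O(1/L)$ and $|\nabla Z|=O(L)$. Hence $|\nabla v|=O(1/L)$.

The leading terms in Lemma \ref{lem:weights} are real, so $\xi(\varphi)=O(1/L)$. On the boundary of $\mathcal M'$ both conclusions of \eqref{eq:regions} hold. Therefore
\[
q(w,w)q(m,m)-q(w,m)^2\geq\kappa^{-2}\textstyle\sum_{i\geq1}w_i^2\ell_i^2\ell_0^2\geq cL^4 .
\]
It follows that $Z(\varphi)=2|Z|^2\geq cL^2$ there. So $v(\varphi)\le-c+O(1/L)<0$, and $v$ points into $\mathcal M'$ along its boundary.

\emph{Step 3: the gain.}
We have $v(f)=if$, so the flow of $v$ preserves $df/f$. It is conformally symplectic on the fibers, so it carries a Lagrangian plane $\Pi$ in a fiber to another such plane. For any vector $\nu$ transverse to the fiber,
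\[
(\Omega/df)(\Pi)=\pm\,(\Omega/f)(\Pi,\nu)\big/(df/f)(\nu).
\]
Take $\nu$ to be a unit normal at the initial instant, and apply Lemma \ref{lem:rate} to $\Theta=\Omega/f$. The term $L^{-2}Z$ contributes $O(1/L)$, again because the leading terms are real. So $\arg(\Omega/df)(\Pi)$ changes at the rate
\[
q(a,m)/q(m,m)+O(1/L).
\]
By \eqref{eq:positive} and \eqref{eq:regions}, this is bounded below by a positive constant on $\mathcal M'$. Fix $\epsilon$ small enough for all of the above to hold.

\emph{Step 4: extension.}
On the fiberwise completion of $\mathcal M'$, choose a lift $\xi_0$ of the rotation field whose flow is exact and conical at infinity. Its time $2\pi$ map represents $\rho$. On $\mathcal M'$ the difference $\xi-\xi_0$ is fiberwise Hamiltonian. Extend its Hamiltonian with compact support. This extends $\xi$, and hence $v$, to the completion. Let $g$ be the time $2\pi$ map of $v$. Interpolating linearly between $v$ and $\xi_0$ gives an isotopy from $g$ to $\rho$. Steps 2 and 3 give the other assertions.
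\end{proof}

\subsection{Degrees in wrapped Floer cohomology}

\begin{thm}\label{thm:degree}
For graded conical Lagrangian discs $K,K'$ there are $c,C>0$ such that $HW^i(K,\rho^{-k}K')=0$ whenever $k\geq0$ and $i>C-ck$.
\end{thm}
\begin{proof}
Identify $\widehat M$ with the completion of $M'$. Choose $H$ as in Proposition \ref{prop:reeb}, with $\{r\le1\}\subset M'$. By Proposition \ref{prop:monodromy}, some iterate $g^{k_0}$ has gain at least $C_0+1$ on $M'$. Its gain on all of $\widehat M$ is at least $-C_1$, for some $C_1$. Choose $t_0$ with $ct_0\geq C_0+C_1+1$, and put
\[
\Psi=g^{k_0}\circ\phi_H^{t_0}.
\]
The map $\phi_H^{t_0}$ preserves $\{r\le1\}$ and has gain at least $-C_0$ there. Elsewhere it has gain at least $C_1+1$. So $\Psi$ has gain at least $1$ everywhere, and it is isotopic to $\rho^{k_0}$.

Write $k=jk_0+k_1$ with $0\le k_1<k_0$, and put $K_1=\rho^{k_1}K$. Then
\[
HW^*(K,\rho^{-k}K')\cong HW^*(\Psi^jK_1,K')=\varinjlim_tHF^*(\phi_H^t\Psi^jK_1,K').
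\]
The phases of $K'$ and of the finitely many $K_1$ are bounded. So the phase of $\phi_H^t\Psi^jK_1$ is at least $j-C$, uniformly in $t\geq0$. After a small perturbation to make the intersections transverse, \eqref{eq:deg} shows that all generators have degree at most $C-j$.
\end{proof}

\section{Periodic cyclic homology via the powers of an ideal}\label{sec:algebra}

This section is purely algebraic. For a complex $P$, let $\tp P$ be the supremum of the degrees in which it has cohomology. For a mixed complex $(C,b,B)$, we equip $C((u))$ and
\[
C^{(j)}=C((u))/u^jC[[u]]
\]
with the differential $b+uB$.

\begin{thm}\label{thm:nil}
Let $R\to A$ be a morphism of unital dg algebras over $\Q$, and let the $R$-bimodule $I$ be its homotopy fiber. Assume that
\begin{enumerate}
\item $R$ is homologically smooth, and each $H^i(R)$ is finite-dimensional;
\item the derived tensor powers $I^{\otimes_Rk}$, $k\geq0$, satisfy $\tp I^{\otimes_Rk}<\infty$, and these numbers tend to $-\infty$.
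\end{enumerate}
Then $HP_*(R)\to HP_*(A)$ is injective.
\end{thm}

If $A$ is acyclic, then $I\simeq R$, and (2) forces $R$ to be acyclic. We exclude this case.

\subsection{A model}
Replace $R$ by a semi-free algebra, whose underlying graded algebra is a tensor algebra $T(V)$. After adding acyclic pairs of generators, we may assume that $R\to A$ is surjective with kernel $I$.

One-sided ideals in a free algebra are free, so each $I^k$ is flat as a graded module on either side. It also computes derived tensor products. To see this, tensor the exact sequence
\begin{equation}\label{eq:small}
0\to R\otimes V\otimes R\to R\otimes R\to R\to0
\end{equation}
with $I^k$ on one side and with any dg module on the other. The result is exact by flatness, and the first two terms of \eqref{eq:small} form a semi-free resolution of the diagonal. In particular $I^k$ represents the derived power $I^{\otimes_Rk}$.

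Put $P_k=I^k/I^{k+1}=I^k\otimes_RA$. Then $P_k\otimes_AP_l=P_{k+l}$, and this tensor product is also derived. Thus $\gr R=\bigoplus P_k$ is the tensor algebra of $P_1$ over $A$.

We write $HH(R,P)$ for the Hochschild complex with coefficients in $P$. Smoothness gives a constant $C_R$ with
\begin{equation}\label{eq:smooth}
\tp HH(R,P)\le\tp P+C_R\qquad\text{for all bimodules } P .
\end{equation}
It also shows that $HH(R,R)$ has finite-dimensional cohomology in each degree.

\subsection{The adic filtration}
Let $C$ be the normalized Hochschild mixed complex of $R$. Let $F^kC$ be spanned by the chains with entries in $I^{k_0},\dots,I^{k_n}$, where $\sum k_i\geq k$. These are mixed subcomplexes, and $\gr^kC$ is the weight $k$ part of the Hochschild complex of $\gr R$. In particular $\gr^0C$ is the Hochschild complex of $A$.

\begin{lemma}\label{lem:lift}
A class in $HP_*(R)$ that vanishes in $HP_*(A)$ lifts to $H^*\big((F^kC)((u))\big)$ for every $k$.
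\end{lemma}
\begin{proof}
The Euler derivation of $\gr R$ acts on $\gr^kC$ as multiplication by $k$. By the Cartan homotopy formula \cite{Goo}, a derivation acts null-homotopically on the periodic complex. So $(\gr^kC)((u))$ is acyclic for $k\geq1$.
\end{proof}

\begin{lemma}\label{lem:bounded}
The numbers $\tp F^kC$ are bounded above, uniformly in $k$.
\end{lemma}
\begin{proof}
Tensor \eqref{eq:small} with $A$ on both sides. The resulting map $A\otimes V\otimes A\to A\otimes A$ has cokernel $A$ and kernel $I/I^2$. So there is a triangle of $A$-bimodules $P_1[1]\to A\otimes^{\mathbb L}_RA\to A$. Tensoring it with $P_k$ and taking Hochschild complexes over $A$ gives a triangle
\[
HH(R,P_k)\longrightarrow HH(A,P_k)\longrightarrow HH(A,P_{k+1})[2].
\]
By hypothesis (2) and \eqref{eq:smooth}, there is an $e$ with $\tp HH(R,P_k)\le e$ for all $k$. So all maps in the sequence
\[
HH(A,P_k)\to HH(A,P_{k+1}[2])\to HH(A,P_{k+2}[4])\to\cdots
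\]
are injective on cohomology in degrees above $e$. They are induced by maps of bimodules. The homotopy colimit of these bimodules is acyclic by (2), and Hochschild homology commutes with homotopy colimits. Hence $\tp HH(A,P_k)\le e$.

The tensor algebra $T=\gr R$ has the exact sequence of bimodules
\[
0\to T\otimes_AP_1\otimes_AT\to T\otimes_AT\to T\to0 .
\]
It exhibits $\gr^kC$, for $k\geq1$, as the cone of a map between two copies of $HH(A,P_k)$. So $\tp\gr^kC\le e$ for all $k\geq0$, and therefore $\tp(C/F^kC)\le e$. Since $\tp C\le e$ after enlarging $e$, we get $\tp F^kC\le e+1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nil}}
Following \cite{CQ}, identify $C$ with the noncommutative differential forms on $R$, and form the quotient mixed complex
\[
\overline C=R\oplus\big(\Omega^1R/[R,\Omega^1R]\big)[1]=R\oplus(R\otimes V)[1].
\]
The map $C\to\overline C$ is a quasi-isomorphism, since it is induced by the comparison of the bar resolution with \eqref{eq:small}. Let $F^k\overline C$ be the image of $F^kC$. Put
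\[
\overline C_k=I^k\oplus(I^k\otimes V)[1].
\]
This is a subcomplex for $b$, although not for $B$, and it computes $HH(R,I^k)$. The Leibniz rule gives
\begin{equation}\label{eq:sandwich}
F^{k+1}\overline C\subset\overline C_k\subset F^k\overline C .
\end{equation}
By \eqref{eq:smooth} and hypothesis (2), $\tp\overline C_k\to-\infty$.

Let $x\in HP_*(R)$ have degree $n$ and vanish in $HP_*(A)$. Fix $j$. We claim that $x$ vanishes in $H^n(C^{(j)})=H^n(\overline C{}^{(j)})$.

A cycle in such a complex is a finite sum $\sum_{l<j}x_lu^l$ with $|x_l|=n-2l>n-2j$. Its lowest nonzero coefficient is a $b$-cycle. If that coefficient is $b$-exact, we can remove it by adding a boundary. By Lemmas \ref{lem:lift} and \ref{lem:bounded}, there is therefore an $l_0<j$ such that, for every $k$, the class $x$ has a representative $\sum_{l_0\le l<j}x_lu^l$ with coefficients in $F^kC$.

Choose $k_1$ such that $\tp\overline C_k\le n-2j$ for all $k\geq k_1$. Take a representative as above with $k=k_1+j-l_0$, and project it to $\overline C$. By \eqref{eq:sandwich}, its lowest coefficient lies in $\overline C_{k-1}$, where it is exact for degree reasons. Removing it gives a representative with coefficients in $F^{k-1}\overline C$ and with $l\geq l_0+1$. After $j-l_0$ such steps nothing is left. This proves the claim.

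The Hochschild homology of $R$ is bounded above and finite-dimensional in each degree. So the cohomology groups of $C^{(j)}$ are finite-dimensional, and there is no $\varprojlim^1$ term. Hence $H^n(C((u)))=\varprojlim_jH^n(C^{(j)})$, and $x=0$. \qed

\section{Higher dilations for rational singularities}\label{sec:rational}

\begin{thm}\label{thm:HP}
Let $X$ be rational. Then the following hold.
\begin{enumerate}
\item $HP_1(\WF(M))=0$. The space $HP_0(\WF(M))$ has dimension $\mu$ and is spanned by the Chern characters of the cocores.
\item The map $HC^-_j(\WF(M))\to HP_j(\WF(M))$ is zero for every $j>0$.
\end{enumerate}
In particular $M$ admits a higher dilation.
\end{thm}
\begin{proof}
We use induction on the number $N$ of equations. If $N=0$, then $M$ is a ball and $\WF(M)=0$. Let $N\geq1$. We saw after \eqref{eq:positive} that $\cX$ is rational, so the theorem holds for its Milnor fiber $E$.

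\emph{Step 1: the variation as an ideal.}
Let $G$ be the direct sum of the cocores of $M$. Choose dg models for
\[
R=\hom(G,G)\longrightarrow A=\hom_\cA(\cup G,\cup G),
\]
and let $I$ be the fiber. For the module $P=\hom(G,K)$ we have $P\otimes_R^{\mathbb L}A\simeq\hom_\cA(\cup G,\cup K)$, because $G$ generates. So Theorem \ref{thm:triangle}(3) says that $P\otimes^{\mathbb L}_RI\simeq\hom(G,\rho^{-1}K)$. Iterating, we obtain
\[
I^{\otimes_Rk}\simeq\hom(G,\rho^{-k}G).
\]
Theorem \ref{thm:degree} now gives hypothesis (2) of Theorem \ref{thm:nil}.

The cone of $I^{\otimes_R(k+1)}\to I^{\otimes_Rk}$ is $\hom(G,\mathcal V(\rho^{-k-1}G))$. It has finite-dimensional total cohomology, since $\cA$ is proper. Together with the degree bound, this shows that each $H^i(R)$ is finite-dimensional. Finally $R$ is smooth by Theorem \ref{thm:OC}. We conclude that
\begin{equation}\label{eq:inj1}
HP_*(\WF(M))=HP_*(R)\longrightarrow HP_*(A)\quad\text{is injective.}
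\end{equation}

\emph{Step 2: comparison with the thimbles.}
By Theorem \ref{thm:triangle}(1), the mixed complex of $\cA$ is equivalent to $\Q^{\mu+\mu'}$, placed in degree $0$. By Theorem \ref{thm:triangle}(2) and Keller's localization theorem \cite{Kel}, there is a long exact sequence
\[
\cdots\to HP_j(A)\to HP_j(\cA)\to HP_j(\WF(E))\to HP_{j-1}(A)\to\cdots .
\]
By induction, $HP_1(\WF(E))=0$, and $HP_0(\WF(E))$ has dimension $\mu'$ and is spanned by Chern characters of objects. These objects lift to $\cA$. Hence $HP_1(A)=0$, and $HP_0(A)$ is a subspace of $HP_0(\cA)$ of dimension $\mu$. Combining this with \eqref{eq:inj1}, we find that $HP_1(\WF(M))=0$, that $\dim HP_0(\WF(M))\le\mu$, and that
\begin{equation}\label{eq:inj2}
HP_*(\WF(M))\longrightarrow HP_*(\cA)\quad\text{is injective.}
\end{equation}

\emph{Step 3: conclusion.}
Each vanishing cycle $V$ defines a proper module over $\WF(M)$, and thus a linear form on $HP_0(\WF(M))$. Its value on the Chern character of $K$ is the Euler characteristic $\pm V\cdot K$. The vanishing cycles span $H_d(M;\Q)$, because $H_d(E)=0$. The cocores span $H_d(M,\partial M;\Q)$. So their Chern characters span a space of dimension at least $\mu$. This proves (1).

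For $j>0$ we have $HC^-_j(\cA)=0$. So (2) follows from \eqref{eq:inj2}. Applying (2) to the class $\sigma\in HC_d^-(\WF(M))$ of Theorem \ref{thm:OC} shows that $\tilde 1$ vanishes in $\widehat{PSH}{}^*(M)$.
\end{proof}

\section{Non-rational singularities}\label{sec:nonrational}

\begin{thm}\label{thm:converse}
If $M$ is $(1,\Lambda)$-uniruled for some $\Lambda$, then $X$ is rational.
\end{thm}

Suppose that $X$ is not rational. Let $j$ be the least index for which $X_j$ is not rational. In this section we put $\cX=X_{j-1}$ and $f=f_j$, and $\Omega$ is a generator of the dualizing sheaf of $\cX$. Thus $\cX$ is klt. We will construct a smooth variety that carries a logarithmic top form, and then cover it by affine lines.

\subsection{A divisor with a logarithmic form}
Since $X_j$ is not canonical, adjunction shows that some exceptional divisor of a log resolution has log discrepancy at most $0$ for $(\cX,X_j)$. So the log canonical threshold $\gamma$ of $f$ satisfies $\gamma\le1$, and it is computed by a divisor over the origin. Let $\mathfrak m$ be the maximal ideal. For large $k$, the ideal $\mathfrak a=(f)+\mathfrak m^k$ also has threshold $\gamma$, and every divisor computing it also computes the threshold of $f$.

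On a klt germ, the threshold of an $\mathfrak m$-primary ideal is computed by a Koll\'ar component \cite{LX}. That is, there is a projective birational map $Y'\to\cX$, an isomorphism off the origin, with the following properties. Its exceptional locus is a prime divisor $S$ computing the threshold of $\mathfrak a$, the pair $(Y',S)$ is plt, and $-S$ is $\Q$-Cartier and relatively ample.

Let $D'$ be the strict transform of $X_j$. Put $m=\operatorname{ord}_Sf$, and let $\nu=\gamma m$ be the log discrepancy of $S$ over $\cX$. The pair $(Y',S+\gamma D')$ is the crepant pullback of $(\cX,\gamma X_j)$. It is log canonical, and it is plt away from $D'$.

The germ $\mathcal Z=\{s^m=f\}\subset\cX\times\C$ has an isolated singularity. Choose a resolution $\widetilde{\mathcal Z}\to\mathcal Z$, given by blowing up an ideal $(g_k)$ supported at the origin. We arrange that $\{s=0\}$ has simple normal crossings and that there is a morphism $\pi:\widetilde{\mathcal Z}\to Y'$. Let $W$ be a component of $\{s=0\}$ that dominates $S$. It is smooth and projective. Put $W^\circ=W\setminus\pi^{-1}(D')$.

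\begin{lemma}\label{lem:form}
There is a nonzero top degree form on $W$ that is holomorphic on $W^\circ$ and has logarithmic poles along $W\setminus W^\circ$.
\end{lemma}
\begin{proof}
Let $\eta$ be the pullback of $s^{-\nu}\Omega$ to $\widetilde{\mathcal Z}$. Then $-\operatorname{div}\eta$ is the crepant pullback of the boundary $S+\gamma D'$. Under a generically finite map, the log discrepancy of a divisor is that of the divisor below it, multiplied by the ramification index. So $\eta$ has at most simple poles, and it has a pole along $W$.

The residue of $\eta$ along $W$ is a nonzero form with logarithmic poles. These lie on the intersections of $W$ with other polar divisors. Blowing up a component of such an intersection gives a divisor of log discrepancy zero, whose center in $Y'$ has codimension at least two. Since the pair is plt away from $D'$, this center lies in $D'$.
\end{proof}

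Choose $e$ such that $-eS$ is Cartier and relatively globally generated, say by functions $h_k$ on $\cX$. Then
\[
\psi=\log\textstyle\sum_k\big|h_k^m/f^e\big|^2
\]
is plurisubharmonic and locally bounded on $Y'\setminus D'$. It tends to $+\infty$ along $D'$.

\subsection{Affine lines from holomorphic discs}

\begin{lemma}\label{lem:lines}
If $M$ is $(1,\Lambda)$-uniruled, then a general point of $W^\circ$ lies in the image of a nonconstant morphism $\mathbb A^1\to W^\circ$.
\end{lemma}
\begin{proof}
The map $(s,f_{j+1},\dots,f_N)$ on $\mathcal Z$ is flat, with central fiber $X$. Define $\varphi_0$ on $\mathcal Z$ by \eqref{eq:phi0}. Then $i\partial\bar\partial\varphi_0$ extends to a K\"ahler form on $\widetilde{\mathcal Z}$. For a small regular value $b$, let $M_b$ be the part of the fiber where $\varphi_0\le c_0$. By Lemma \ref{lem:rug}, it is homotopic to $M$.

We first check that one constant $\Lambda$ works for all $M_b$. Fix a small regular value $b_0$, and join $b$ to $b_0$ by a short path of regular values. On the shell $c_0\le\varphi_0\le c_0+1$ the map is a submersion, including along $X$. So symplectic parallel transport along a short path cannot cross this shell. It therefore embeds $M_b$ exactly in the domain $\{\varphi_0\le c_0+1\}$ of the fiber over $b_0$. That domain is uniruled, and its constant applies to every $M_b$.

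Let $p\in W^\circ$ lie on no other component of $\{s=0\}$. Choose points $p_k\to p$ lying in smooth fibers $M_{b_k}$ on which $s\ne0$. Then $b_k\to0$. Using the integrable complex structure, we get proper holomorphic maps $u_k:\Sigma_k\to\operatorname{int}M_{b_k}$ through $p_k$, of area at most $\Lambda$. Each $\Sigma_k$ is simply connected and non-compact.

Apply target-local Gromov compactness \cite{Fis} in $\widetilde{\mathcal Z}$. After trimming the curves near $\{\varphi_0=c_0\}$, a subsequence converges to a nodal curve of genus zero in $\{s=0\}$. Its boundary lies away from the exceptional set. By monotonicity of area, some nonconstant component passes through $p$. This component lies in $W$, so it has no boundary. It is thus a map $u:\mathbb P^1\to W$.

It remains to show that at most one point of $\mathbb P^1$ maps to $\pi^{-1}(D')$. Remove from $\mathbb P^1$ small discs around the nodes and around the points mapping to $\pi^{-1}(D')$. For large $k$ the complement embeds in $\Sigma_k$, and $u_k\to u$ on it. Since $\Sigma_k$ is homeomorphic to a plane, all but one of the boundary circles bound a disc in $\Sigma_k$ on the side away from this complement. After passing to a subsequence, the exceptional circle does not depend on $k$.

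On each of these discs, the maximum principle bounds $\psi\circ u_k$ by its values on the boundary circle, uniformly in $k$. So $\psi\circ u$ is bounded above near the corresponding point of $\mathbb P^1$. That point therefore does not map to $\pi^{-1}(D')$.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
The morphisms $\mathbb A^1\to W^\circ$ form countably many algebraic families. By Lemma \ref{lem:lines}, there is therefore a dominant, generically finite morphism $\mathbb A^1\times U\to W^\circ$ with $U$ smooth. The form of Lemma \ref{lem:form} pulls back to a nonzero top degree form on $\mathbb A^1\times U$, with logarithmic poles at infinity. Contracting it with a frame of $U$ at a general point gives a nonzero $1$-form on $\mathbb P^1$ with at most one simple pole. This is impossible.
\end{proof}

Theorem \ref{thm:HP} gives (1)$\Rightarrow$(2) in Theorem \ref{thm:main}, and Theorem \ref{thm:converse} gives (4)$\Rightarrow$(1). The remaining implications were recalled in Section \ref{sec:setup}, so Theorem \ref{thm:main} is proved.

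\begin{proof}[Proof of Corollary \ref{cor:main}]
For (1), let $Q\subset M$ be closed, exact, aspherical and spin. Viterbo restriction is unital and circle equivariant \cite{Zhao,Zhou}, so a disc cotangent bundle of $Q$ inherits a higher dilation. The space of contractible loops in $Q$ is equivariantly homotopy equivalent to $Q$ with the trivial action. By Viterbo's theorem the unit then survives in periodic symplectic cohomology, which is a contradiction.

For (2), the class $\sigma$ vanishes in $HP_d(\WF(M))$. So it lies in the image of the Connes map $HC_{d-1}\to HC^-_d$, which is the definition of exactness.

For (3), the Milnor fiber of $X'$ embeds exactly in a rescaled copy of $M$. It is therefore $(1,\Lambda)$-uniruled for some $\Lambda$, and Theorem \ref{thm:converse} applies.
\end{proof}

\end{document}
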